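# Torpid mixing throughout the ordered phases of the six-vertex model, and the exact threshold for the directed-loop algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics, the directed-loop algorithm, and every other local Markov chain for the six-vertex model on the $n\times n$ grid need time $e^{\Omega(n)}$ to mix whenever one of the weights $a,b,c$ exceeds the sum of the other two. This holds with free boundary conditions and on even tori. For all other positive weights, we prove that the directed-loop algorithm mixes in polynomial time. Its mixing threshold is therefore exactly the physical phase boundary.

## 1. Introduction

### 1.1 The model and the chains

Fix $a,b,c>0$. Constants may depend on these weights. Place the faces of the square lattice at $\mathbb Z^2$ and its vertices at $(\mathbb Z+\frac12)^2$. For $n\ge3$, call the $n^2$ vertices in $[0,n]^2$ *lattice vertices*. The *torus* identifies opposite sides of this square. The *box* instead attaches the $4n$ edges leaving the square to one extra vertex $v_\infty$. Let $m=\Theta(n^2)$ be the number of edges.

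Cut each edge into two half-edges. A *state* orients the half-edges so that exactly half of those at each vertex point inward. We identify a state with its set $S$ of incoming half-edges. A lattice vertex $v$ has weight

- $w_v=a$ if its incoming pair is {west, south} or {north, east};
- $w_v=b$ if it is {west, north} or {south, east};
- $w_v=c$ if it is {west, east} or {north, south}.

The vertex $v_\infty$ has weight 1, and $w(S)=\prod_v w_v$.

An edge is *empty* if it contains no element of $S$, and *full* if it contains two. Such edges are *defects*. Let $\Omega$ be the set of states without defects and $\Omega'$ the set with exactly one empty and one full edge. Put $\widehat\Omega=\Omega\cup\Omega'$ and $Z=w(\Omega)$. In $\Omega$ the condition at $v_\infty$ is automatic, so the box has free boundary conditions.

*Glauber dynamics* runs on $\Omega$ and reverses the boundary of a face when that boundary is a directed cycle.

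The *directed-loop algorithm* [CLL, Liu] runs on $\widehat\Omega$. With probability $1/2$ it holds. Otherwise it picks a uniformly random pair of half-edges sharing a vertex and proposes to reverse both. It accepts the result $S'$ with probability $\min(1,w(S')/w(S))$ if $S'\in\widehat\Omega$, and rejects it otherwise. The moves at $v_\infty$ are the boundary moves.

A chain on $\Omega$ or $\widehat\Omega$ is *$\ell$-local* if $\pi\propto w$ is stationary and each step changes the arrows at no more than $\ell$ lattice vertices. Glauber dynamics is 4-local and the directed-loop algorithm is 1-local. We write $t_{\rm mix}$ for the worst-case time to come within total variation distance $1/4$ of $\pi$.

### 1.2 Previous results

**Antiferroelectric phase, $c>a+b$.** Liu [Liu] showed torpid mixing of both chains for $c\ge2.639\max(a,b)$. Fahrbach and Randall [FR] showed it for Glauber dynamics on the box when $ac+bc+3ab<c^2$. Neither result reaches the conjectured threshold. For $a=b=1$ they require $c\ge2.639$ and $c>3$ respectively, while the phase is $c>2$.

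**Ferroelectric phases, $a>b+c$ or $b>a+c$.** Liu showed that the directed-loop algorithm is torpid on the torus. Fahrbach and Randall constructed special fixed boundary conditions that make Glauber dynamics slow. Neither result covers free boundary conditions.

**Disordered phase.** Cai, Liu and Lu [CLL] showed that the directed-loop algorithm mixes rapidly when $a^2,b^2,c^2$ satisfy the triangle inequalities. Chen and Liu [CL] recently gave an FPRAS for $Z$ whenever $a,b,c$ satisfy them, by a different algorithm.

### 1.3 New results

**Theorem 1.** *Consider any $\ell$-local chain on the box or the torus, with $n$ sufficiently large.*

*(a) Suppose $c>a+b$, with $n$ even in the case of the torus. There is $\varepsilon=\varepsilon(a,b,c)>0$ such that $t_{\rm mix}\ge e^{\varepsilon n}$ whenever $\ell\le\varepsilon n$.*

*(b) Suppose $a>b+c$. Then*
$$t_{\rm mix}\ge\Big(\frac a{b+c}\Big)^{n-\ell}e^{-O(\sqrt n\log n)}.$$
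*The same holds with $a$ and $b$ exchanged.*

**Theorem 2.** *Suppose $a\le b+c$, $b\le a+c$ and $c\le a+b$. Then the directed-loop algorithm has spectral gap at least $1/(112m^5)$ and mixing time $O(m^6)$. This holds on the box, on the torus, and on every loopless 4-regular multigraph with $m$ edges whose half-edges at each vertex are labelled by the four directions.*

**Corollary.** *On boxes and even tori, the directed-loop algorithm mixes in polynomial time if $a,b,c$ satisfy the triangle inequalities, and needs time $e^{\Omega(n)}$ otherwise.*

We do not prove rapid mixing of Glauber dynamics in the disordered phase.

### 1.4 Sources of ideas

Monochromatic crosses are used as a bottleneck in [Ran, Liu]. We replace the path counting of [Liu, FR] by a renormalization argument in the graphical representation of [GP, RS]. Its input is Proposition 4. For $a=b$, an estimate of this kind was proved for the Ashkin–Teller model by Aoun, Dober and Glazman [ADG]. Our proof for all $a,b$ follows their general plan, including a surgery argument from [CIV].

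Theorem 2 starts from a Poincaré inequality restricted to defect-free states. Such inequalities, and their proof by recursively built flows, come from recent work on the permanent and on common bases of matroids [CVY, OAI]. We claim no novelty for that method, and we prove the version we need. We then extend the inequality to the whole state space using the pairing decomposition of [CLL].

## 2. A bottleneck lemma and the ferroelectric phases

Let $\mathcal A$ be a set of states disjoint from its image $\bar{\mathcal A}$ under reversal of all arrows. Call $S$ *safe* if the states differing from $S$ at no more than $\ell$ lattice vertices all lie in $\mathcal A$, or all lie in $\bar{\mathcal A}$.

**Lemma 3.** *If $\pi(\text{unsafe})\le\delta$, then every $\ell$-local chain has $t_{\rm mix}\ge1/(16\delta)$.*

*Proof.* We may assume $\delta\le1/2$. Reversal preserves $\pi$, so $1/4\le\pi(\mathcal A)\le1/2$. Start the chain from $\pi(\cdot\mid\mathcal A)$. Its law is at most $4\pi$ at all times, and it can leave $\mathcal A$ only from an unsafe state. So it has left $\mathcal A$ by time $t$ with probability at most $4\delta t$. At time $t_{\rm mix}$ this probability is at least $1/4$. ∎

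**Proof of Theorem 1(b).** A reflection exchanges $a$ and $b$, so assume $\rho=(b+c)/a<1$. Give a half-edge the sign $+$ if it points north or east, and $-$ otherwise. The $a$-vertices are those whose four signs agree. Let $N(S)$ count the other lattice vertices.

Let $\mathcal A$ be the set of states with a row and a column of vertices all of whose half-edges have sign $+$. It is disjoint from $\bar{\mathcal A}$. If $N(S)+4+\ell<n$, then $S$ is safe. Indeed, some row and some column avoid the non-$a$ vertices, the endpoints of defects, and any $\ell$ further vertices. All signs on that row and column agree.

Now pair the half-edges at each lattice vertex independently at random. With probability $b/(b+c)$, pair west with east and south with north. Otherwise pair west with north and south with east. Say that $S$ *fits* if paired half-edges have equal signs. Checking the three vertex types gives
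$$w(S)=a^{n^2}\rho^{N(S)}\,\mathbb P(S\text{ fits}).\tag{1}$$

Fix the pairings and the set of defective edges. Inside $[0,n]^2$ the half-edges form $2n$ strands running north and east. In a fitting state, one sign on a strand determines all its signs. We count the fitting states with $N(S)=k$.

Give the vertex $(v_1,v_2)$ the level $v_1+v_2-n$, and let $N_d$ count the non-$a$ vertices at level $d$. Put $K=\lceil\sqrt n\rceil$. Some $d\in\{1,\dots,K\}$ has $N_{d-1}+N_d\le2k/K$.

List the west and south half-edges of the level-$d$ vertices from northwest to southeast. They lie on $2n-2d$ distinct strands, and their edges form a zigzag path between levels $d-1$ and $d$. Each sign change in the list is caused by a non-$a$ vertex on this path or by a defect. So there are at most $2k/K+2$ changes.

The state is determined by $d$, the first sign in the list, the positions of the changes, and one sign on each of the other $2d$ strands. The count is therefore at most $2K\,4^K(2n)^{2+2k/K}$.

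There are at most $m^2$ defect sets, and $Z\ge a^{n^2}$. By (1),
$$\pi(N=k)\le e^{O(\sqrt n)}\big(\rho\,(2n)^{2/K}\big)^k .$$
Summing over $k\ge n-\ell-4$ gives $\pi(\text{unsafe})\le\rho^{n-\ell}e^{O(\sqrt n\log n)}$. Apply Lemma 3. ∎

## 3. The antiferroelectric phase

In Sections 3 and 4 we assume $c>a+b$. Distances are in the sup norm, and $\Lambda_r=[-r,r]^2$.

### 3.1 Heights, colours and marks

A face $(x_1,x_2)$ is *even* or *odd* according to the parity of $x_1+x_2$. A half-edge is *green* if the face to the left of its arrow is odd, and *red* otherwise. An edge is a defect exactly when its halves have different colours.

A *height function* $h$ is an integer function on faces that is even on even faces and changes by $\pm1$ across each edge. It encodes the arrows that have the higher face on their left. Its *spin* is $\sigma=1$ where $h\equiv0,1\pmod4$, and $\sigma=-1$ elsewhere. An edge is green exactly when its two faces have equal spins.

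Two *diagonals* pass through each vertex, each joining two opposite faces. One joins even faces and the other joins odd faces. The even diagonals form a square lattice, and the odd diagonals form its planar dual. Give SW–NE diagonals weight $a$ and NW–SE diagonals weight $b$.

At a $c$-vertex, $h$ is constant along both diagonals. At an $a$- or $b$-vertex, it is constant only along the diagonal of that weight. The same holds for $\sigma$. Conversely, on a simply connected region, any spin configuration that is constant along at least one diagonal at every vertex comes from a height function, unique up to adding a multiple of 4.

A *mark* at $v$ is a value $\omega_v\in\{-,0,+\}$, with the order $-<0<+$.

- The mark $+$ opens only the even diagonal. Its weight $p_v(+)$ is the weight of that diagonal.
- The mark $-$ opens only the odd diagonal. Its weight $p_v(-)$ is the weight of that diagonal.
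- The mark $0$ opens both diagonals. Its weight is $p_v(0)=c-a-b>0$.

A diagonal that is the only open one at its vertex is a *wall*. Thus the even walls and the open odd diagonals are dual bond configurations. Walls of different parities never meet.

A mark is *compatible* with the arrows at $v$ if the height is constant along its open diagonals. Equivalently, half-edges at $v$ that are not separated by a wall have the same colour. This colour condition implies that two arrows point in and two point out. We have
$$w_v=\sum_{\omega_v\text{ compatible}}p_v(\omega_v).\tag{2}$$
To *draw marks* given the arrows means to choose compatible marks independently, with probabilities proportional to their weights.

### 3.2 Mark measures

Let $U$ be a finite set of vertices. A *wiring* identifies some even faces with each other and some odd faces with each other. The associated *mark measure* is
$$\phi(\omega)\propto2^{k(\omega)}\prod_{v\in U}p_v(\omega_v).$$
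Here $k(\omega)$ counts the clusters formed by the open diagonals on the faces incident to $U$, after wiring.

Conditioning on some marks gives a mark measure on the other vertices. Given all other marks, the odds of $-,0,+$ at $v$ are
$$p_v(-)2^{I_{\rm even}}:p_v(0):p_v(+)2^{I_{\rm odd}}.$$
Here $I_{\rm even}$ indicates that the ends of the even diagonal at $v$ are not otherwise connected, and $I_{\rm odd}$ is defined likewise. In particular, each mark has conditional probability at least some $\beta>0$.

The indicator $I_{\rm even}$ decreases with $\omega$, and $I_{\rm odd}$ increases. By the Holley and FKG theorems [GHM], mark measures are positively associated. They increase stochastically when even wiring is added or odd wiring is removed. The same holds if some vertices are restricted to the marks $\{-,0\}$ with arbitrary positive weights. In that case the measure also increases with the relative weight of $0$ at those vertices.

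Let $\phi_U^+$ be the measure that wires together all even faces having a corner outside $U$, with no odd wiring. For a square $\Lambda$, we write $\phi^+_\Lambda$ when $U$ is the set of vertices in $\Lambda$. Every measure considered below, conditioned on the marks outside a square $\Lambda$, is dominated on $\Lambda$ by $\phi^+_\Lambda$.

The next estimate is proved in Section 4.

**Proposition 4.** *For a face $o$, let $E_L(o)$ be the event that $o+\Lambda_L$ contains a path of even walls of diameter at least $L/2$. Then $\phi^+_{o+\Lambda_{3L}}(E_L(o))\to0$ as $L\to\infty$, for $o$ of either parity.*

Translation by $(1,0)$ exchanges the parities. So for large $L$, a wall path of either parity with diameter at least $L/2$ in $o+\Lambda_L$ is unlikely, whatever the marks outside $o+\Lambda_{3L}$.

### 3.3 Proof of Theorem 1(a)

Let $\phi_G$ be the mark measure on all lattice vertices of the box or even torus, with no wiring.

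**Step 1: coarse graining.** Fix a small $\delta>0$, and then a large even $L$. Put $M=\lfloor n/L\rfloor-7$ and $Q=[3L,(M+3)L]^2$. Call a site $z\in\{3,\dots,M+3\}^2$ *bad* if $Lz+\Lambda_L$ contains a wall path of diameter at least $L/2$.

By Proposition 4, $z$ is bad with probability at most $\delta$ given all marks outside $Lz+\Lambda_{3L}$. These larger squares share no vertices when their sites are distinct and congruent modulo 6. So any $j$ given sites are all bad with probability at most $\delta^{j/36}$.

Call $\omega$ *good* if every self-avoiding path of $M$ sites, with diagonal steps allowed, has fewer than $M/2$ bad sites. For small enough $\delta$,
$$\phi_G(\text{not good})\le(M+1)^2\,8^M2^M\delta^{M/72}\le e^{-M}.\tag{3}$$

Let $\omega$ be good, and let $T$ be a set of at most $M/18$ lattice vertices. Let $O$ be the union of the walls, the points of $\mathbb Z^2$, and the closed unit squares centred at $T$. We claim that no curve in $O\cap Q$ joins opposite sides of $Q$.

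Suppose one does. The cells $Lz+\Lambda_{L/2}$ that it meets contain a self-avoiding path of $M$ sites. For at most $9|T|\le M/2$ of these sites, $Lz+\Lambda_L$ meets a unit square centred at $T$. For each remaining site, the curve follows walls from $Lz+\Lambda_{L/2}$ to $Lz+\partial\Lambda_L$, so the site is bad. This contradicts goodness.

By planar duality, $Q\setminus O$ therefore contains a left–right crossing curve and a top–bottom crossing curve.

**Step 2: good marks imply safety.** The diagonals divide the unit square centred at a vertex into four triangles, each containing one half-edge. Give each triangle the colour of its half-edge. Let $\mathcal A$ be the set of states for which the interior of the green region contains curves crossing $Q$ in both directions. Crossings in different directions intersect, so $\mathcal A\cap\bar{\mathcal A}=\emptyset$.

Suppose $\ell+4\le M/18$, and let $S\in\widehat\Omega$ be compatible with a good $\omega$. Let $S'$ differ from $S$ at no more than $\ell$ lattice vertices. Take $T$ to consist of these vertices and the lattice endpoints of the defects of $S$.

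Off $O$, the colourings of $S$ and $S'$ agree and are locally constant. The two crossing curves from Step 1 intersect, so they have one common colour in both states. Thus $S$ and $S'$ both lie in $\mathcal A$ or both lie in $\bar{\mathcal A}$. Hence $S$ is safe.

**Step 3: counting compatible states.** Let $\mathcal N(\omega)$ be the number of states in $\Omega$ compatible with $\omega$. In terms of colours, these states are the solutions of a homogeneous linear system over $\mathbb F_2$. Prescribing a set of defective edges changes only the right-hand side of that system. So each defect set admits at most $\mathcal N(\omega)$ compatible states.

A solution of the homogeneous system has an even number of red edges at each lattice vertex. Among colourings with this property, those arising from face spins form a subgroup, of index 1 on the box and index 4 on the torus. The solutions in this subgroup correspond to spins that are constant on clusters, up to a global sign. Hence
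$$2^{k(\omega)-1}\le\mathcal N(\omega)\le2^{k(\omega)+1}.$$

By (2), $Z=\sum_\omega\mathcal N(\omega)\prod_vp_v(\omega_v)$. By (2), Step 2 and (3),
$$w(\text{unsafe})\le m^2\sum_{\omega\text{ not good}}\mathcal N(\omega)\prod_vp_v(\omega_v)\le4m^2e^{-M}Z.$$
Since $M=\Theta(n)$, Lemma 3 completes the proof. ∎

**Remark.** On the torus Glauber dynamics is reducible, since it conserves flux. The bound also holds for its restriction to the zero-flux states, those with a periodic height function. To see this, apply Step 1 to all translates of $Q$. With probability $1-o(1)$, every wall cluster lifted to the plane has diameter less than $ML$. The lifted open odd diagonals then have a unique infinite cluster. This cluster is periodic and the height is constant on it, so the flux is zero. The zero-flux states thus form a reversal-invariant set of weight $(1-o(1))Z$, and Lemma 3 applies to it.

## 4. Proof of Proposition 4

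### 4.1 Published inputs

Since $c>a+b$, there is $s>0$ with $\sqrt{a^2+s^2}+\sqrt{b^2+s^2}=c$. Define $t_a,t_b>0$ by $a\sinh t_a=b\sinh t_b=s$. Then
$$c=ae^{t_a}+be^{-t_b}=ae^{-t_a}+be^{t_b}.\tag{4}$$
Put $\lambda=t_a+t_b$ and $\sqrt q=2\cosh\lambda$, so that $q>4$.

Consider the random-cluster model on the even lattice with weight $q^{k(\xi)}\prod_{e\in\xi}y_e$, where $k(\xi)$ counts clusters. Take $y_e=\sqrt q\,a/b$ on SW–NE diagonals and $y_e=\sqrt q\,b/a$ on the others. Let $\mathsf{FK}$ be its infinite-volume free measure. Since $a/b=\sinh t_b/\sinh t_a$, these are the isoradial weights of a rectangular lattice with angle $\pi t_a/\lambda$.

We use three published theorems.

**(A)** [DLM, Theorem 1.2], extending [DGHMT]. The probability $\mathsf{FK}(0\leftrightarrow\partial\Lambda_r)$ decays exponentially in $r$.

**(B)** [GP, Theorem 2]. For $c>a+b$, consider a Gibbs measure for height functions that is tail trivial and invariant under parity-preserving translations. It is the limit of the finite-volume measures with boundary heights $\{j,j+1\}$, for some integer $j$, and it satisfies $\mathbb E[h(0,0)+h(1,0)]=2j+1$. In particular, it is not invariant under $h\mapsto-h$.

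**(C)** [She; DRT, Theorem 1.5]. No translation-invariant, positively associated bond percolation on the square lattice has almost surely both a unique infinite cluster and a unique infinite dual cluster.

Below, a *cycle* is a simple cycle of even or of odd diagonals. We write $\Gamma\to\infty$ when the cycle $\Gamma$ surrounds $\Lambda_r$ with $r\to\infty$. Let $D_r$ be the event that even walls join $0$ to $\partial\Lambda_r$.

### 4.2 Walls do not percolate

**Lemma 5.** *$\epsilon_r:=\phi^+_{\Lambda_r}(D_r)\to0$ as $r\to\infty$.*

*Proof.* By the usual monotonicity arguments, $\phi_U^+$ decreases to a limit $\phi^+$ as $U$ exhausts the lattice. The limit is invariant and ergodic under parity-preserving translations, is positively associated, and has finite energy. Since $\limsup_r\epsilon_r\le\phi^+(D_j)$ for every $j$, it suffices to show that even walls do not percolate under $\phi^+$.

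Suppose they do. By ergodicity and the Burton–Keane theorem [BK], they almost surely have exactly one infinite cluster, and their dual has at most one. By (C), the dual has none. So every square is almost surely surrounded by a cycle of even walls that belongs to the infinite cluster. We will construct a Gibbs measure contradicting (B).

For an even cycle $\Gamma$, let $U$ be the set of vertices strictly inside it. Let $\mu_\Gamma$ be the law, with weight $\prod_{v\in U}w_v$, on height functions on and inside $\Gamma$ that vanish on $\Gamma$. Draw marks given $h$. By (2) and the spin correspondence, the marks have law $\phi_U^+$.

Fix a square $B$ and $\delta>0$. Let $\Gamma_R$ be the outermost cycle of even walls in $\Lambda_R$ that surrounds $B$. Choose $R$ so that, with $\phi^+$-probability at least $1-\delta$, this cycle exists and belongs to the infinite cluster.

Couple $\phi^+_U$ above $\phi^+$. As $\Gamma\to\infty$, the two samples agree on $\Lambda_R$ with probability tending to 1. So for large $\Gamma$, with probability at least $1-2\delta$, they have the same $\Gamma_R$ and even walls join it to $\Gamma$ in the upper sample. In that case $h=0$ on $\Gamma_R$.

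The event $\{\Gamma_R=\gamma\}$ depends only on marks on or outside $\gamma$. Moreover, the marks $+$ on $\gamma$ impose no condition on odd faces. So, given this event and the heights and marks on or outside $\gamma$, with $h=0$ on $\gamma$, the heights inside have law $\mu_\gamma$. This has two consequences.

First, for all large $\Gamma$, the restriction of $\mu_\Gamma$ to $B$ is within $2\delta$ in total variation of one fixed mixture of the measures $\mu_\gamma$. Hence $\mu_\Gamma$ converges locally to a probability measure $\mu$ as $\Gamma\to\infty$. The limit is a Gibbs measure and is invariant under $h\mapsto-h$. It does not depend on the sequence of cycles, so it is invariant under parity-preserving translations.

Second, let $X$ be a local event. Choose $B$ so large that $|\mu_\gamma(X)-\mu(X)|\le\delta$ for every $\gamma$ surrounding $B$, and choose $R$ as above. Conditioning on $\Gamma_R$ and letting $\Gamma\to\infty$ gives
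$$|\mu(X\cap X')-\mu(X)\mu(X')|\le3\delta$$
for every local event $X'$ determined by the heights outside $\Lambda_R$. By approximation, this holds for all events determined by those heights. Thus $\mu$ is tail trivial, contradicting (B). ∎

### 4.3 A comparison measure

Let $\Gamma$ be an odd cycle. For a vertex $v$ on $\Gamma$, let $t_v$ be $t_a$ or $t_b$ according to the weight of the diagonal of $\Gamma$ through $v$.

Define $\psi_\Gamma$ to be the following mark measure on the vertices on or inside $\Gamma$. The even faces outside $\Gamma$ are wired together. Each vertex $v$ on $\Gamma$ is restricted to the marks $-$ and $0$, with weights $1$ and $e^{t_v}-1$.

By (4), $ae^{t_a}>c-b$ and $be^{t_b}>c-a$. So for $v$ on $\Gamma$,
$$e^{t_v}-1>p_v(0)/p_v(-).$$
The monotonicity in Section 3.2 now gives, for $\Gamma$ contained in a square $\Lambda$,
$$\phi^+_\Lambda\big(\,\cdot\mid\Gamma\text{ is open, and the marks strictly outside }\Gamma\big)\preceq\psi_\Gamma.\tag{5}$$

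**Lemma 6.** *There are constants $C,\alpha>0$ and a law $\nu$ of marks on the whole lattice, invariant under parity-preserving translations, with the following properties.*

*(i) If $\Gamma$ surrounds $\Lambda_{2L-1}$, then the restrictions of $\psi_\Gamma$ and $\nu$ to $\Lambda_L$ are within $Ce^{-\alpha L}$ in total variation.*

*(ii) For odd faces $x,y$ inside $\Gamma$, the $\psi_\Gamma$-probability that they lie in one open cluster disjoint from $\Gamma$ is at most $Ce^{-\alpha|x-y|}$.*

*Proof.* We first sample $\psi_\Gamma$ by the Baxter–Kelland–Wu construction [BKW].

Choose one diagonal at each vertex strictly inside $\Gamma$, giving it its weight $a$ or $b$. At vertices on $\Gamma$, choose the diagonal of $\Gamma$. The lattice edges inside $\Gamma$ split into loops that turn at every vertex without crossing a chosen diagonal. Orient each loop, with weight $e^\lambda$ for clockwise and $e^{-\lambda}$ for counterclockwise. The orientations correspond bijectively to height functions $h$ that equal 1 on $\Gamma$ and are constant along chosen diagonals.

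Let $\xi$ be the graph of chosen even diagonals on the even faces inside $\Gamma$. By Euler's formula, the number of loops is $2k(\xi)+|\xi|$ minus a constant. Summing over orientations gives a factor $\sqrt q$ per loop. So $\xi$ has the free random-cluster law with the weights of Section 4.1, and it is dominated by $\mathsf{FK}$. Given $\xi$, the loop orientations are independent.

Next we find the law of $h$. Give a turn beside a chosen diagonal of weight $a$ the factor $e^{t_a/2}$ if it turns right, and $e^{-t_a/2}$ if it turns left. Use $t_b$ in the same way for the other diagonals. Turns of the first kind switch between east and north, or between west and south. The direction of a simple loop makes one net revolution, so a clockwise loop makes two net right turns of each kind. Hence the factors along a loop multiply to its weight $e^{\pm\lambda}$.

A right turn goes around a lower face, and a left turn goes around a higher face. At an interior $a$- or $b$-vertex the diagonal is forced and the two factors cancel. At an interior $c$-vertex the two choices of diagonal have total weight $c$, by (4). At a vertex $v$ on $\Gamma$ there is one turn, around the interior even face $f_v$. Therefore $h$ has law proportional to
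$$\prod_{v\text{ strictly inside}}w_v\prod_{v\text{ on }\Gamma}\big(1+(e^{t_v}-1)\mathbf 1[h(f_v)=0]\big).$$

Give the exterior even faces height 0, and draw marks given $h$, using the modified weights on $\Gamma$. By (2) and the spin correspondence, the marks have law $\psi_\Gamma$. Given the marks, each cluster other than those of $\Gamma$ and of the wired exterior has a uniformly random spin.

*(i)* Define $\nu$ by starting from a sample $\xi'$ of $\mathsf{FK}$, orienting its loops independently as above, and drawing marks. All loops are finite by (A).

Use the standard monotone coupling $\xi\subseteq\xi'$ that first explores the $\xi'$-clusters of the faces outside $\Lambda_{2L-2}$. The unexplored edges have the same free law in both samples, so we take them equal. By (A), the explored clusters miss $\Lambda_L$ except with probability exponentially small in $L$.

When they miss it, the clusters meeting $\Lambda_L$ are the same in both samples. Every loop through a vertex of $\Lambda_L$ is a boundary component of one of these clusters. We can therefore use the same orientations for these loops and the same marks in $\Lambda_L$.

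*(ii)* Given marks for which the event holds, the cluster has spin $-1$ with probability $1/2$. Its height is then different from 1, so none of its faces is joined to $\Gamma$ by chosen odd diagonals. By duality, a cycle of $\xi$ surrounds the whole cluster. This cycle passes through $x+(j,0)$ for some $j\ge1$ and has diameter at least $\max(j,|x-y|)$. Apply (A) and sum over $j$. ∎

### 4.4 Exponential decay of walls under $\nu$

**Lemma 7.** *For all large $r$, $\nu(D_r)\le4re^{-\alpha r/4}$.*

*Proof.* We use wall paths to enclose a long odd cluster, and then apply Lemma 6(ii).

By Lemma 5, fix $K$ with $1-\epsilon_K\ge e^{-\alpha/2}$, and let $r\ge K+3$. There are $4r$ even faces on $\partial\Lambda_r$. For one of them, $z$, even walls join $0$ to $z$ within $\Lambda_r$ with $\nu$-probability at least $\theta:=\nu(D_r)/(4r)$. We treat the case $z_1=r$; the other three sides are handled identically. Put $\kappa=z_2/r\in[-1,1]$.

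For a large integer $N$, consider the parallelogram
$$R=\{x:\ 0<x_1<Nr,\ |x_2-\kappa x_1|<2r\}.$$
Let $F$ be the increasing event that both of the following hold.

- The translates of the connection event above by $jz\pm(0,4r)$ occur for all $0\le j<N$ and both signs.
- Two fixed zigzag paths of $8r$ even diagonals consist of walls. One joins $(0,\pm4r)$ within $-1\le x_1\le0$. The other joins $Nz\pm(0,4r)$ within $Nr\le x_1\le Nr+1$.

The event $F$ depends only on marks outside $R$. On $F$, a closed walk of even walls winds around $R$. By positive association and Lemma 6(i),
$$\liminf_{\Gamma\to\infty}\psi_\Gamma(F)\ge\beta^{16r}\theta^{2N}.$$

Fix a path $W$ in the even lattice with one face on each line $x_1=r,\dots,(N-1)r$, staying in $|x_2-\kappa x_1|\le2$. Then $y+\Lambda_{K+1}\subset R$ for each $y\in W$. Let $F'$ be the decreasing event that no $y\in W$ is joined to $y+\partial\Lambda_K$ by even walls.

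Given the marks outside $R$, each of these conditions has probability at least $1-\epsilon_K$. Positive association of the conditional measure gives $\psi_\Gamma(F'\mid F)\ge e^{-\alpha Nr/2}$.

On $F'$, duality gives an open odd cycle in $R$ that surrounds $W$ and its wall clusters. This cycle has diameter at least $(N-2)r$. On $F$ it is not connected to $\Gamma$, because open odd diagonals cannot cross even walls. Summing Lemma 6(ii) over pairs of faces in $R$ yields
$$\beta^{16r}\theta^{2N}e^{-\alpha Nr/2}\le C'(Nr^2)^2e^{-\alpha(N-2)r}.$$
Take $2N$-th roots and let $N\to\infty$. This gives $\theta\le e^{-\alpha r/4}$. ∎

### 4.5 Completing the proof of Proposition 4

Centre all squares at $o$, and write $\phi=\phi^+_{\Lambda_{3L}}$ and $E=E_L(o)$. Let $Y$ be the set of even faces on $\partial\Lambda_{2L}$ that even walls join to $\partial\Lambda_{3L}$. There are $8L$ candidates, and each belongs to $Y$ with probability at most $\epsilon_L$. So for $\delta>0$,
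$$\phi(|Y|>8\delta L)\le\epsilon_L/\delta.\tag{6}$$

Setting the marks at the four corners of every face of $Y$ to $0$ makes $Y$ empty and does not affect $E$. Hence $\phi(E,\,Y=Y_0)\le\beta^{-4|Y_0|}\phi(E,\,Y=\emptyset)$ for each set $Y_0$. Summing over $Y_0$,
$$\phi(E,\,|Y|\le8\delta L)\le e^{g(\delta)L}\,\phi(E,\,Y=\emptyset),\tag{7}$$
where $g(\delta)\to0$ as $\delta\to0$.

If $Y=\emptyset$, duality gives an open odd cycle in $\Lambda_{3L}$ surrounding $\Lambda_{2L-1}$. The event that the outermost such cycle equals $\Gamma$ is the intersection of $\{\Gamma\text{ is open}\}$ with an event determined strictly outside $\Gamma$. Since $E$ is increasing, (5) and Lemmas 6(i) and 7 give
$$\phi(E,\,Y=\emptyset)\le\max_\Gamma\psi_\Gamma(E)\le(2L+1)^2\,\nu(D_{\lfloor L/2\rfloor})+Ce^{-\alpha L}\le e^{-\alpha L/10}$$
for large $L$.

Choose $\delta$ with $g(\delta)<\alpha/10$. Then (6), (7) and Lemma 5 show that $\phi(E)\to0$. ∎

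## 5. Rapid mixing under the triangle inequalities

Let $H$ be the set of $2m$ half-edges. In this section we define $\Omega$, $\Omega'$ and $\widehat\Omega$ by their conditions on edges alone, and set $w=0$ on subsets of $H$ that are not states. For $f:\widehat\Omega\to\mathbb R$, put
$$\mathcal E(f)=\sum_{\substack{\{S,S'\}\subset\widehat\Omega\\|S\triangle S'|=2}}\min\big(w(S),w(S')\big)\big(f(S)-f(S')\big)^2,\qquad \mathcal V(f)=\sum_{S\in\Omega}w(S)\big(f(S)-\bar f\big)^2,$$
where $\bar f$ is the weighted mean of $f$ on $\Omega$. The pairs with a nonzero coefficient in $\mathcal E$ are exactly the directed-loop moves.

### 5.1 Stable polynomials

A real polynomial is *stable* if it has no zero at which every variable has positive imaginary part. We use these standard facts [COSW, Wag].

- The following operations give a stable polynomial or zero: products, differentiation, identifying variables, substituting a real number for a variable, and deleting all monomials that are not multiaffine. The same therefore holds for extracting the coefficient of a power of one variable.
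- A nonzero quadratic form with nonnegative coefficients is stable if and only if its Hessian has exactly one positive eigenvalue.

Define
$$F_w(x)=\sum_Sw(S)\prod_{p\in H\setminus S}x_p.$$
This polynomial is a product over vertices. A vertex of degree four contributes a quadratic form whose Hessian has eigenvalues
$$a+b+c,\quad a-b-c,\quad b-a-c,\quad c-a-b.$$
The vertex $v_\infty$ contributes an elementary symmetric polynomial, which is stable. So $F_w$ is stable under the hypotheses of Theorem 2.

### 5.2 The variance on defect-free states

**Proposition 8.** *Let $w\ge0$ be any weight on the $m$-subsets of $H$ such that $F_w$ is stable and $w(\Omega)>0$. Then $\mathcal V(f)\le2m^2\mathcal E(f)$ for all $f$.*

*Proof.* Substitute $x_p+\varepsilon\sum_{p'}x_{p'}$ for each $x_p$ in $F_w$, and take the multiaffine part. The result is stable, gives positive weight to every $m$-subset, and tends to $F_w$ as $\varepsilon\to0$. By continuity, we may assume that $w$ is positive on all $m$-subsets.

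A *pinning* prescribes, on some edges, the single half-edge that belongs to $S$. The other edges are *free*. We show by induction on the number $d$ of free edges that $\mathcal V\le2md\,\mathcal E$, where both quantities and the mean are restricted to sets respecting the pinning. The case $d=0$ is trivial.

Fix a pinning with $d\ge1$; all sets below respect it. Let $Z_0$ be the total weight of the sets without defects. Let $Z_{ij}$ be the total weight of those whose only defects are the empty edge $i$ and the full edge $j$.

**Step 1: there is a free edge $e$ with $Z_{ej}\le Z_0$ for every other free edge $j$.**

Impose the pinning on $F_w$ by extracting coefficients, and identify the two variables of each free edge $i$ to one variable $y_i$. Extracting the linear coefficient on all free edges except $i,j$ leaves the stable polynomial $Z_{ij}y_i^2+Z_0y_iy_j+Z_{ji}y_j^2$. Thus $4Z_{ij}Z_{ji}\le Z_0^2$.

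Keeping three edges $i,j,k$ and differentiating in $y_i$ gives the stable quadratic form
$$2y_i(Z_{ik}y_j+Z_{ij}y_k)+Z_{jk}y_j^2+Z_0y_jy_k+Z_{kj}y_k^2.$$
Its Hessian has exactly one positive eigenvalue, so its determinant
$$8\big(Z_0Z_{ij}Z_{ik}-Z_{ij}^2Z_{jk}-Z_{ik}^2Z_{kj}\big)$$
is nonnegative. Thus $Z_{ij}Z_{jk}\le Z_0Z_{ik}$.

These two inequalities show that the relation $i\prec j$ defined by $Z_{ij}>Z_0$ is asymmetric and transitive. Take $e$ to be a maximal element.

**Step 2: a recursive construction.** Write $e=\{s,t\}$, and number the other free edges $1,\dots,r$, where $r=d-1$. A *word* $\alpha=(\alpha_1,\dots,\alpha_k)$ chooses a half-edge $\alpha_i$ of each edge $i\le k$. Put $A_\alpha=\{s,t,\alpha_1,\dots,\alpha_k\}$.

For $p\in A_\alpha$, let $\mathcal S_\alpha(p)$ consist of the sets that meet the edges $e,1,\dots,k$ exactly in $A_\alpha\setminus\{p\}$ and contain one half-edge of each later edge. These sets lie in $\widehat\Omega$. Let $z_\alpha(p)$ be their total weight.

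For $l>k$, let $z_{\alpha,l}(p,p')$ be the total weight of the sets that meet $e,1,\dots,k$ exactly in $A_\alpha\setminus\{p,p'\}$, contain both halves of $l$, and contain one half of each other later edge. Put
$$Q_{\alpha,l}(y)=\sum_{\{p,p'\}\subset A_\alpha}z_{\alpha,l}(p,p')\,y_py_{p'},$$
where the sum is over pairs of distinct elements.

Write $z_s=z_\emptyset(s)$ and $z_t=z_\emptyset(t)$, so that $Z_0=z_s+z_t$. Let $D$ be the weighted mean of $f$ on $\mathcal S_\emptyset(s)$ minus its weighted mean on $\mathcal S_\emptyset(t)$.

We define vectors $u_\alpha\in\mathbb R^{A_\alpha}$ satisfying
$$\sum_pu_\alpha(p)z_\alpha(p)=0.\tag{8}$$
Start with $u_\emptyset(s)=1/z_s$ and $u_\emptyset(t)=-1/z_t$. Let $\alpha$ have length $k<r$, and let edge $k+1$ be $\{g,g'\}$. For $p\in A_\alpha$,
$$\mathcal S_\alpha(p)=\mathcal S_{\alpha g}(p)\sqcup\mathcal S_{\alpha g'}(p),\qquad\mathcal S_{\alpha g}(g)=\mathcal S_{\alpha g'}(g').\tag{9}$$
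Let $\zeta_\alpha$ be the weight of $\mathcal S_{\alpha g}(g)$, and put
$$\delta_\alpha=\sum_{p\in A_\alpha}u_\alpha(p)z_{\alpha g}(p)=-\sum_{p\in A_\alpha}u_\alpha(p)z_{\alpha g'}(p).$$
Extend $u_\alpha$ by $u_{\alpha g}(g)=-\delta_\alpha/\zeta_\alpha$ and $u_{\alpha g'}(g')=\delta_\alpha/\zeta_\alpha$. Both extensions satisfy (8).

The two new entries are opposite. So by (9), for every $k$,
$$\sum_{|\alpha|=k}\sum_pu_\alpha(p)\sum_{S\in\mathcal S_\alpha(p)}w(S)f(S)=D.\tag{10}$$
For $l>k+1$ we likewise have $z_{\alpha,l}(p,p')=z_{\alpha g,l}(p,p')+z_{\alpha g',l}(p,p')$ and $z_{\alpha g,l}(p,g)=z_{\alpha g',l}(p,g')$. The same cancellation gives, for all $k<l$,
$$\sum_{|\alpha|=k}Q_{\alpha,l}(u_\alpha)=Q_{\emptyset,l}(u_\emptyset)=-\frac{Z_{el}}{z_sz_t}.\tag{11}$$

**Step 3: bounding the energy.** Let $R_k=\sum_{|\alpha|=k}\sum_pu_\alpha(p)^2z_\alpha(p)$. Then
$$R_0=\frac{Z_0}{z_sz_t},\qquad R_{k+1}-R_k=2\sum_{|\alpha|=k}\frac{\delta_\alpha^2}{\zeta_\alpha}.$$

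Fix $\alpha$ of length $k<r$. By identifying variables and extracting coefficients in $F_w$, impose the pinning, exclude the half-edges of $1,\dots,k$ not chosen by $\alpha$, and require one half of each edge after $k+1$. Write $y_p$ for the variables of $A_\alpha$, and $x,x'$ for those of $g,g'$. What remains is the stable quadratic form
$$Q_{\alpha,k+1}(y)+x'\sum_py_pz_{\alpha g}(p)+x\sum_py_pz_{\alpha g'}(p)+\zeta_\alpha xx'.$$
Substitute $y=u_\alpha$, $x=X-\delta_\alpha/\zeta_\alpha$ and $x'=X+\delta_\alpha/\zeta_\alpha$. The result is
$$\zeta_\alpha X^2+Q_{\alpha,k+1}(u_\alpha)+\delta_\alpha^2/\zeta_\alpha.$$
By stability its roots are real, so $\delta_\alpha^2/\zeta_\alpha\le-Q_{\alpha,k+1}(u_\alpha)$. By (11) and Step 1,
$$R_r\le\frac{Z_0+2\sum_lZ_{el}}{z_sz_t}\le\frac{2mZ_0}{z_sz_t}.\tag{12}$$

**Step 4: the induction.** For $|\alpha|=r$, each $\mathcal S_\alpha(p)$ contains a single set $S_{\alpha,p}$. For fixed $\alpha$, any two of these sets differ by one exchange, and their union determines $\alpha$. Let $S_\alpha^*$ be one of largest weight. By (8) and (10),
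$$D=\sum_{\alpha,p}u_\alpha(p)\,w(S_{\alpha,p})\big(f(S_{\alpha,p})-f(S^*_\alpha)\big).$$
Cauchy–Schwarz gives $D^2\le R_r\mathcal E$. By (12), $z_sz_tD^2/Z_0\le2m\mathcal E$.

Let $\mathcal V_1,\mathcal V_2$ and $\mathcal E_1,\mathcal E_2$ refer to the two ways of also pinning $e$. Then $\mathcal E_1+\mathcal E_2\le\mathcal E$, and the induction hypothesis gives
$$\mathcal V=\mathcal V_1+\mathcal V_2+\frac{z_sz_t}{Z_0}D^2\le2m(d-1)\mathcal E+2m\mathcal E.\qquad∎$$

### 5.3 States with defects, and the proof of Theorem 2

We return to the six-vertex weights. A *pairing* $\Pi$ matches up the half-edges at every vertex. Write $S\sim\Pi$ if each pair contains exactly one element of $S$.

At a vertex of degree four, give the pairing that matches west with east the weight $(a+b-c)/2$. Give the one matching west with north the weight $(a+c-b)/2$, and the one matching west with south the weight $(b+c-a)/2$. At $v_\infty$, give every pairing the weight $1/(2n)!$. Let $\eta(\Pi)\ge0$ be the product of these weights. Then
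$$w(S)=\sum_\Pi\eta(\Pi)\,\mathbf 1[S\sim\Pi].\tag{13}$$

The edges and the pairs of $\Pi$ split $H$ into closed trails. Fix a direction on each trail. Let $S\in\Omega'$ with $S\sim\Pi$. Exactly half of the half-edges of each trail belong to $S$, so the empty and full edges lie on the same trail.

Starting at the empty edge, reverse successive pairs along this trail. Each reversal moves the empty edge one step, until it cancels the full edge. This gives a path of at most $m$ directed-loop moves from $S$ to a state $S^\Pi\in\Omega$. Every state $T$ on the path satisfies $T\sim\Pi$.

Given $\Pi$, such a state $T$, and the original positions of the empty and full edges, we recover $S$ by undoing the reversals. So for fixed $\Pi$, each state lies on at most $m^2$ of these paths.

By Cauchy–Schwarz,
$$\big(f(S)-\bar f\big)^2\le2\big(f(S^\Pi)-\bar f\big)^2+2m\sum_{\text{steps }\{T,T'\}}\big(f(T)-f(T')\big)^2.$$
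Multiply by $\eta(\Pi)$ and sum over $\Pi$ and over $S\in\Omega'$ with $S\sim\Pi$. By (13), the pairings compatible with both $T$ and $T'$ have total weight at most $\min(w(T),w(T'))$. Hence
$$\sum_{S\in\Omega'}w(S)\big(f(S)-\bar f\big)^2\le2m^2\mathcal V(f)+2m^3\mathcal E(f).$$
Adding $\mathcal V(f)$ and applying Proposition 8 gives
$$w(\widehat\Omega)\operatorname{Var}_\pi f\le(2m^2+4m^4+2m^3)\,\mathcal E(f)\le8m^4\mathcal E(f).$$

Let $J$ be the number of pairs of half-edges sharing a vertex. On a 4-regular graph $J=3m$, and on the box $J=6n^2+\binom{4n}2\le7m$. The Dirichlet form of the directed-loop algorithm is $\mathcal E(f)/(2J\,w(\widehat\Omega))$. Its spectral gap is therefore at least $1/(16Jm^4)\ge1/(112m^5)$.

The chain is lazy and reversible, and $\log(1/\pi_{\min})=O(m)$. The standard spectral bound [LP] gives $t_{\rm mix}=O(m^6)$. ∎
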